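\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, hyperref, geometry, enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}

\begin{document}
\title{\normalsize\MakeUppercase{\textbf{On the Termination of Flips for K\"ahler Varieties with Irregular Covers}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every minimal model program of a compact K\"ahler klt pair $(X,B)$ terminates if $X$ has a finite cover, branched in codimension one only along $B$, whose general Albanese fiber is of general type. The dimension is arbitrary and $K_X+B$ need not be pseudo-effective. We also prove termination on non-uniruled compact K\"ahler varieties of numerical algebraic dimension zero.
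\end{abstract}

\section{Introduction}

We prove the following two theorems. In both, the extremal rays may be chosen arbitrarily.

\begin{theorem}\label{thmA}
Let $(X,B)$ be a $\Q$-factorial compact K\"ahler klt pair. Suppose there is a finite cover $\tilde X\to X$ whose branch divisors are components of $B$, such that the general fiber of the Albanese map of $\tilde X$ is of general type. Then every $(K_X+B)$-MMP terminates.
\end{theorem}

Here the Albanese map is that of a resolution, and ``general fiber'' means a connected component of a general fiber over the image. A point is of general type, so $\tilde X$ may be any variety of maximal Albanese dimension.

We say that $X$ has \emph{numerical algebraic dimension zero} if every nef line bundle on every compact K\"ahler manifold bimeromorphic to $X$ has vanishing real first Chern class.

\begin{theorem}\label{thmB}
Let $(X,B)$ be a $\Q$-factorial compact K\"ahler klt pair. Suppose $X$ is not uniruled and has numerical algebraic dimension zero. Then every $(K_X+B)$-MMP terminates.
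\end{theorem}

The Albanese map was used to construct good minimal models by Fujino \cite{Fuj} and Lai \cite{Lai} for projective varieties, and by Das--Hacon \cite{DH} and Huang \cite{Hua} for K\"ahler varieties. The existence problem has since been settled, building on \cite{HX} and on the abundance theorems \cite{OAI1}.

\begin{theorem}[{\cite[Corollary 1.2]{HW}}]\label{gmm}
A compact K\"ahler klt pair $(X,B)$ with $K_X+B$ pseudo-effective has a good minimal model.
\end{theorem}

These models are obtained from an MMP with scaling. Whether an \emph{arbitrary} MMP terminates remains open; see the list of problems in \cite{HX}. Termination is known for K\"ahler fourfolds \cite{OAI2}. In higher dimensions, recent progress has relied on a big divisor. Han, Qi and Zhuang \cite{HQZ} bounded the local volumes, and hence the Cartier indices, along any projective MMP of general type. The preprint \cite{TF} proves termination when the boundary contains an ample divisor. Shokurov's strategy \cite{Sho} for deducing termination from such bounds needs the following theorem, recently proved by Landi.

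\begin{theorem}[{\cite{Lan}}]\label{lsc}
For a complex algebraic klt pair $(Y,B_Y)$, the function $y\mapsto\mld_y(Y,B_Y)$ on closed points is lower semicontinuous.
\end{theorem}

When $\tilde X=X$ in Theorem~\ref{thmA}, the Albanese map contracts all flipping curves, and one is in a relative general type situation. A nontrivial cover creates a new difficulty. Flipping curves lift to curves of positive genus, which move in the torus and whose degrees need not be bounded. The crepant boundary on $\tilde X$ is not effective, and there may be no big divisor whose singularities are controlled by the MMP.

For example, let $E$ be the elliptic curve with an automorphism of order $6$. Let $X$ be any log resolution of $(E^4/\mu_6)^k$, and let $B$ be a small multiple of the branch divisor. Then $B$ is not big and $K_X+B$ is not pseudo-effective, but Theorem~\ref{thmA} applies. The same difficulty occurs in Theorem~\ref{thmB}, since a torus without meromorphic functions may contain large abelian subvarieties.

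As in \cite{HQZ}, we bound local volumes. The new point is that the polarization of the torus is allowed to depend on the model $X'$. We regard a K\"ahler form of $X'$ as a current on the cover and take its upper envelopes along a flag of abelian subvarieties. Together with the transference theorem for lattices, this produces an endomorphism $f$ such that a fixed system of theta functions, pulled back by $f$, has uniformly mild base locus on $X'$. These theta functions give enough local holomorphic functions on $X'$ to bound the Cartier index (Theorem~\ref{index}).

We do not prove the termination conjecture in general. The method does not treat strict Calabi--Yau factors, and we could not remove non-uniruledness from Theorem~\ref{thmB}.

\section{Preliminaries}

\subsection{Minimal Model Programs}

Boundaries are effective $\Q$-divisors. On a $\Q$-factorial variety, $K_X$ and all global Weil divisors are $\Q$-Cartier. We write $a(E,X,B)$ for the \emph{log} discrepancy.

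\begin{definition}
A $(K_X+B)$-MMP is a sequence of $\Q$-factorial compact K\"ahler pairs $(X_i,B_i)$, starting from $(X,B)$, with projective bimeromorphic morphisms $X_i\to Z_i\leftarrow X_{i+1}$ to normal varieties, such that:
\begin{enumerate}[label=(\arabic*)]
\item $X_i\to Z_i$ is not an isomorphism, and $-(K_{X_i}+B_i)$ is ample over $Z_i$;
\item $X_{i+1}\to Z_i$ is small or an isomorphism, $B_{i+1}$ is the transform of $B_i$, and $K_{X_{i+1}}+B_{i+1}$ is ample over $Z_i$.
\end{enumerate}
\end{definition}

Let $\Sigma_i\subset Z_i$ be the image of the exceptional locus of $X_i\to Z_i$. Both morphisms are isomorphisms over $Z_i\setminus\Sigma_i$. The negativity lemma \cite[Lemma 1.3]{Wan} gives $a(E,X_i,B_i)\le a(E,X_{i+1},B_{i+1})$, with strict inequality if the center of $E$ lies over $\Sigma_i$; see \cite[Lemma 3.38]{KM}.

For a subvariety $U\subsetneq X$, let $\mld_U(X,B)$ be the least log discrepancy of a divisor with center $U$. Take a log resolution $\mu:\hat X\to X$ of a klt pair and write $K_{\hat X}+\sum b_jE_j=\mu^*(K_X+B)$. Then
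\begin{equation}\label{mldformula}
\mld_U(X,B)=\min_{\mu(\hat U)=U}\Bigl(\operatorname{codim}\hat U-\sum_{E_j\supset\hat U}b_j\Bigr),
\end{equation}
where $\hat U$ runs over subvarieties of $\hat X$. In particular, $\mld_x=\mld_U+\dim U$ for general $x\in U$; cf.\ \cite{Amb}.

\subsection{Analytic klt Germs}

An analytic germ need not be algebraic. The next lemma lets us apply algebraic results nevertheless.

\begin{lemma}\label{thick}
Let $x\in(X,B)$ be an analytic klt germ with $K_X$ $\Q$-Cartier. There are an algebraic klt germ $x\in(Y,B_Y)$ with $K_Y$ $\Q$-Cartier, and a regular sequence $u_1,\dots,u_m$ of holomorphic functions on it, such that:
\begin{enumerate}[label=(\arabic*)]
\item each $Y_i=\{u_1=\dots=u_i=0\}$ is klt, and $Y_m=X$;
\item $\mld_y(Y,B_Y)=\mld_y(X,B)+m$ for $y\in X$ near $x$;
\item if $r(K_Y+B_Y)$ is Cartier at $x$, then so is $r(K_X+B)$.
\end{enumerate}
\end{lemma}

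\begin{proof}
Embed $(X,x)$ in $(\CC^N,0)$ with coordinates $z$, and take a projective log resolution $\mu$ as above. Then $\hat X$ and the $E_j$ come from closed subschemes of a projective space over $\CC\{z\}$. For each exceptional $E_j$, choose two elements of $\CC\{z\}$ that vanish on $E_j$ and whose common zeros have codimension $2$ in $X$.

By Popescu's theorem \cite{Pop}, $\CC\{z\}$ is a filtered colimit of smooth $\CC[z]$-algebras. So these schemes descend to schemes $\hat Y\supset E'_j$ over one such algebra $\Lambda$. Let $o\in\operatorname{Spec}\Lambda$ be the image of the closed point. Enlarging $\Lambda$, we may assume that near the fiber over $o$:
\begin{itemize}
\item $\hat Y$ is locally defined by $\operatorname{codim}\hat X$ equations;
\item $E'_j$ is locally defined in $\hat Y$ by one equation;
\item the chosen elements descend and vanish on $E'_j$.
\end{itemize}
The map $\Lambda\to\CC\{z\}$ is an analytic section of $\operatorname{Spec}\Lambda\to\CC^N$. It is cut out by part $u=(u_1,\dots,u_m)$ of a local coordinate system, and $u=0$ cuts $\hat X$ and $E_j$ out of $\hat Y$ and $E'_j$. By the Jacobian criterion, near the fiber over $o$ the scheme $\hat Y$ is smooth, $\sum E'_j$ has simple normal crossings, and $u$ is a submersion on $\hat Y$ and on every stratum.

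After shrinking, let $\nu:\hat Y\to Y$ be the Stein factorization over $\operatorname{Spec}\Lambda$. Put $\hat Y_i=\{u_1=\dots=u_i=0\}\subset\hat Y$. Since $R^1\mu_*\OO_{\hat X}=0$, Nakayama's lemma and the sequences
$$0\to\OO_{\hat Y_{i-1}}\xrightarrow{u_i}\OO_{\hat Y_{i-1}}\to\OO_{\hat Y_i}\to0$$
give $R^1\nu_*\OO_{\hat Y_i}=0$ and $\nu_*\OO_{\hat Y_i}=\OO_{Y_i}$ near $x$. Hence $Y_i$ is normal and $Y_m=X$. The map $\hat Y_i\to Y_i$ has connected fibers, some of them finite, so it is bimeromorphic. The same sequences, twisted by a line bundle on $\hat Y$, show that a trivialization on $\hat X$ lifts to one near $\nu^{-1}(x)$.

If $E_j$ is exceptional, then so is $E'_j\cap\hat Y_i$, because of the two chosen elements. Thus $B_Y=\nu_*\sum b_jE'_j$ is effective. A multiple of $K_{\hat Y}+\sum b_jE'_j$ is trivial on $\hat X$, hence near $\nu^{-1}(x)$. So $K_Y+B_Y$ is $\Q$-Cartier with pullback $K_{\hat Y}+\sum b_jE'_j$, and $(Y,B_Y)$ is klt. The same argument with $B=0$ applies to each $Y_i$, including $Y_0=Y$, and proves (1). Restriction to $\hat X$ gives (3). Finally, (2) follows from \eqref{mldformula}, since $\nu^{-1}(y)=\mu^{-1}(y)$.
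\end{proof}

For an algebraic klt germ $x\in Y$ of dimension $N$, the local volume is $\widehat\vol(x,Y)=\inf_w a(w,Y)^N\vol(w)$. Here $w$ runs over divisorial valuations centered at $x$, and
$$\vol(w)=\lim_{\lambda\to\infty}N!\,\lambda^{-N}\dim\bigl(\OO_{Y,x}/\{w\ge\lambda\}\bigr).$$

\begin{theorem}[{\cite[Corollary 1.4]{XZ}}]\label{xz}
Every $\Q$-Cartier Weil divisor on $Y$ has Cartier index at most $N^N/\widehat\vol(x,Y)$ at $x$.
\end{theorem}

We have no control of $m$ in Lemma~\ref{thick}, so the next estimate must be independent of $m$. It is a form of adjunction for local volumes; cf.\ \cite{LZ}.

\begin{lemma}\label{local}
Let $x\in(X,B)$ be as in Lemma~\ref{thick}, with $\dim X=n$ and $bB$ integral. Suppose we are given $C>0$, an integer $k>0$, and subspaces $P_l\subset\OO_{X,x}$ for $l\in k\mathbb N$, such that
\begin{enumerate}[label=(\arabic*)]
\item $P_lP_{l'}\subset P_{l+l'}$ and $\dim P_l\ge l^n/n!$;
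\item $\ord_Eg\le Cl\,a(E,X)$ for all nonzero $g\in P_l$ and all divisors $E$ over the germ.
\end{enumerate}
Then the Cartier index of $b(K_X+B)$ at $x$ is at most $(Cn)^n$.
\end{lemma}

\begin{proof}
Take $Y$ from Lemma~\ref{thick} and put $N=n+m$. For a nonzero holomorphic germ $g$ on $Y$, write successively
$$g=u_1^{e_1}g_1,\qquad g_1|_{Y_1}=u_2^{e_2}g_2,\qquad\dots,$$
with $g_i|_{Y_i}\ne0$. Set $e(g)=(e_1,\dots,e_m)$ and $\ini(g)=g_m|_X$. Then $e$ is additive and $\ini$ is multiplicative.

Suppose $\ini(g)\in P_l$ and $c\cdot\max(Cl,e_1,\dots,e_m)<1$. Then $(X,c\dv\ini(g))$ is klt. If $(Y_i,c\dv g_i|_{Y_i})$ is klt, then $(Y_{i-1},Y_i+c\dv g_i)$ is plt by inversion of adjunction. (The proof of \cite[Theorem 5.50]{KM} applies to analytic germs, by the vanishing theorem of \cite{Nak}.) Hence $(Y_{i-1},ce_iY_i+c\dv g_i)$ is klt. By descending induction, $(Y,c\dv g)$ is klt.

Fix a divisorial valuation $w$ centered at $x\in Y$, and put $\alpha=a(w,Y)$. We have shown that the semigroup
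$$\{(Cl,\,e(g),\,w(g)/\alpha):\ini(g)\in P_l\}\subset\R^{m+2}$$
does not meet the open convex cone $\{(y_0,\dots,y_m,t):t>\max y_i\}$. Neither does its convex hull. Separating the two sets, we obtain $\beta_0,\dots,\beta_m\ge0$ with sum $1$ such that
\begin{equation}\label{sep}
w(g)/\alpha\le\beta_0Cl+\sum_{i\ge1}\beta_ie_i(g)\qquad\text{whenever }\ini(g)\in P_l .
\end{equation}

Fix $\lambda>0$. For each $e\in\mathbb N^m$ with $\sum\beta_ie_i<\lambda/\alpha$, choose $l(e)\in k\mathbb N$ with $\beta_0Cl(e)+\sum\beta_ie_i<\lambda/\alpha$. Lift a basis of $P_{l(e)}$ to $Y$ and multiply it by $u^e$. Let $g$ be a nontrivial linear combination of all these functions, and let $e$ be the lexicographically least exponent that occurs. Then $e(g)=e$ and $\ini(g)\in P_{l(e)}$, so $w(g)<\lambda$ by \eqref{sep}. Therefore
$$\dim\bigl(\OO_{Y,x}/\{w\ge\lambda\}\bigr)\ge\sum_el(e)^n/n! .$$
The left side is finite, so all $\beta_i$ are positive. Taking each $l(e)$ maximal and letting $\lambda\to\infty$, we get
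$$\alpha^N\vol(w)\ge\frac1{(C\beta_0)^n\beta_1\cdots\beta_m}\ge\frac{N^N}{(Cn)^n},$$
where the last step is the inequality of arithmetic and geometric means. Now apply Theorem~\ref{xz} and Lemma~\ref{thick}(3).
\end{proof}

\subsection{Termination under Bounded Index}

The following is Shokurov's argument \cite{Sho}, written for K\"ahler varieties.

\begin{proposition}\label{term}
Let $(X_i,B_i)$ be an MMP of a klt pair. If there is an integer $I>0$ such that every $I(K_{X_i}+B_i)$ is Cartier, then the MMP terminates.
\end{proposition}

\begin{proof}
By Theorem~\ref{lsc} and Lemma~\ref{thick}(2), the sublevel sets of $x\mapsto\mld_x(X_i,B_i)$ are closed analytic subsets. In particular, this function is at most $n=\dim X$.

Suppose the MMP is infinite. Let $F_i\subset X_i$ and $F_i^+\subset X_{i+1}$ be the preimages of $\Sigma_i$. The numbers $\min_{U\subset F_i}\mld_U(X_i,B_i)$ lie in the finite set $\frac1I\mathbb Z\cap(0,n]$. Let $\alpha$ be the least value taken infinitely often. Discarding finitely many steps, we may assume all these numbers are at least $\alpha$. Choose $d$ such that, for infinitely many $i$, the set $F_i$ contains a $d$-dimensional subvariety $U_i$ with $\mld_{U_i}=\alpha$. Put
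$$N_i=\{x\in X_i:\mld_x(X_i,B_i)\le\alpha+d\}.$$
Then $U_i\subset N_i$ and $N_i\setminus F_i\cong N_{i+1}\setminus F_i^+$. Every subvariety of $F_i^+$ has minimal log discrepancy greater than $\alpha$, so $\dim(N_{i+1}\cap F_i^+)<d$.

Let $\mathcal Z_i\subset H_{2d}(N_i,\Q)$ be spanned by the $d$-dimensional subvarieties. The spaces $\mathcal Z_i$ and $\mathcal Z_{i+1}$ have the same image in the Borel--Moore homology of $N_i\setminus F_i$. The second maps injectively, since $H_{2d}(N_{i+1}\cap F_i^+)=0$. So $\dim\mathcal Z_i\ge\dim\mathcal Z_{i+1}$. The class of $U_i$ maps to zero, and it is nonzero because $X_i$ is K\"ahler. Thus the inequality is strict infinitely often, which is absurd.
\end{proof}

\subsection{Two Lemmas on Tori}

We identify real $(1,1)$-classes on a torus with constant forms. For a quasi-psh function $\varphi$ on a manifold $M$ and a divisor $E$ over $M$, let $\nu_E(\varphi)$ be the generic Lelong number along $E$, normalized by $\nu_E(\log|g|^2)=\ord_Eg$.

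\begin{lemma}\label{envelope}
Let $T_0\subset T$ be complex tori. Let $M$ be a compact K\"ahler manifold with a free $T_0$-action and an equivariant map $M\to T$. Let $\theta$ be a constant $(1,1)$-form on $T$ that is positive on $T_0$, let $\sigma$ be a closed $(1,1)$-form pulled back from $M/T_0$, and let $\varphi$ be $(\theta+\sigma)$-psh on $M$.

Let $(P,\theta_P)$ be a flat K\"ahler torus, and let $g:P\to T_0$ be a homomorphism with image $K$ such that $g^*\theta\le h\theta_P$, where $h>0$. Let $\eta\ge0$ be the pullback of $\theta|_K$ by the $\theta$-orthogonal projection $\operatorname{Lie}T\to\operatorname{Lie}K$. Then there is a $(\theta-\eta+\sigma)$-psh function $\psi$ such that
$$0\le\nu_E(\varphi)-\nu_E(\psi)\le Ch\,a(E,M)$$
for all divisors $E$ over $M$. The constant $C$ depends only on $(P,\theta_P)$.
\end{lemma}

\begin{proof}
Put $\psi(y)=\max_{t\in K}\varphi(t\cdot y)$. This function is $K$-invariant and $(\theta+\sigma)$-psh, and $\psi\ge\varphi$. Locally, the orthogonal projection gives an equivariant map $M\to\operatorname{Lie}K$, which splits $M$ as the product of an open subset of $\operatorname{Lie}K$ and a slice. The current $\theta-\eta+\sigma+dd^c\psi$ is pulled back from the slice, and $\eta$ vanishes on the slice. So this current is positive.

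By \cite{Tia}, there is $c>0$ such that $\int_Pe^{-c(\chi-\max\chi)}$ is bounded uniformly over all $\theta_P$-psh functions $\chi$. Apply this to $\chi(t)=\varphi(g(t)\cdot y)/h$, and integrate in $y$ against an invariant volume form. We find that $e^{-c(\varphi-\psi)/h}$ is integrable on $M$.

Near a very general point of $E=\{z=0\}$, we have $\varphi\le\nu_E(\varphi)\log|z|^2+O(1)$. We also have $\psi=\nu_E(\psi)\log|z|^2+\psi'$, where $\psi'$ has Lelong number zero. By Skoda's theorem, every power of $e^{-\psi'}$ is integrable near that point. The change of variables formula and H\"older's inequality now give $c(\nu_E(\varphi)-\nu_E(\psi))/h\le a(E,M)$.
\end{proof}

Next, let a finite group $G$ act by group automorphisms on an abelian variety $A$, preserving a polarization $\theta_0$. Let $R$ be the ring of endomorphisms commuting with $G$. The inner product defined by $\theta_0$ on $H_1(A,\R)$ identifies a constant $(1,1)$-form $\Theta$ with a self-adjoint operator $\hat\Theta$. The adjoint $\dagger$ preserves $R_\Q$. For $g\in R_\R$, put
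$$N_\Theta(g)=\Tr(g^\dagger\hat\Theta g).$$
If $g^*\Theta\ge0$, then $g^*\Theta\le N_\Theta(g)\theta_0$.

\begin{lemma}\label{lattice}
Let $A_0\subset A$ be a $G$-invariant abelian subvariety. There is a constant $C$ with the following property. Let $\Theta$ be a positive $G$-invariant constant $(1,1)$-form such that $N_\Theta(g)\ge1$ for all nonzero $g\in R$. Then there is $f\in R$ with $f(A)=f(A_0)=A_0$ and
$$f^*\theta_0\cdot\Gamma\le C\,\Theta\cdot\Gamma\qquad\text{for every curve }\Gamma\subset A.$$
\end{lemma}

\begin{proof}
The rational pairing $\Tr(fg)$ on $R_\Q$ is nondegenerate, so a fixed multiple of the dual lattice lies in $R$. By the transference theorem \cite{Ban}, the first minimum of a Euclidean lattice times the last minimum of its dual is at most the rank. Hence there are $f_1,\dots,f_r\in R$, forming a basis of $R_\Q$, such that
\begin{equation}\label{dual}
\Tr(f_ig)^2\le C_1N_\Theta(g)\qquad\text{for all }g\in R_\R,
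\end{equation}
with $C_1$ independent of $\Theta$.

Given $\Gamma$, let $\iota:J\to A$ be the homomorphism from the Jacobian of its normalization, and let $\iota^\dagger$ be its adjoint for the two polarizations. A positive multiple $\gamma$ of $\iota\iota^\dagger\in\operatorname{End}(A)_\Q$ satisfies $\xi\cdot\Gamma=\Tr(\hat\xi\gamma)$ for all constant $(1,1)$-forms $\xi$. We use only $G$-invariant $\xi$, so we may replace $\gamma$ by its average. Then $\gamma\in R_\R$ and $\gamma\ge0$.

Take $g=\gamma f_i^\dagger$. Then $\Tr(f_ig)=f_i^*\theta_0\cdot\Gamma$, and
$$N_\Theta(g)=\Tr(f_i\gamma\hat\Theta\gamma f_i^\dagger)\le\Tr(\gamma^{1/2}\hat\Theta\gamma^{1/2})\Tr(f_i\gamma f_i^\dagger)=(\Theta\cdot\Gamma)(f_i^*\theta_0\cdot\Gamma).$$
So \eqref{dual} gives $f_i^*\theta_0\cdot\Gamma\le C_1\Theta\cdot\Gamma$.

By Poincar\'e reducibility, we can fix $\pi\in R$ with $\pi(A)=\pi(A_0)=A_0$. The polynomial $g\mapsto\det(\pi g|_{H_1(A_0)})$ on $R_\Q$ is nonzero and has degree at most $2\dim A$. So it is nonzero at some $\sum m_if_i$ with integers $0\le m_i\le2\dim A$. Then $f=\pi\sum m_if_i$ has the required properties.
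\end{proof}

\section{Proof of the Main Theorems}

We treat both theorems in one setting. Fix the following data.
\begin{itemize}
\item Complex tori $T_0\subset T$, and a projective manifold $V$ of general type with Albanese map $V\to T/T_0$.
\item A normal compact variety $S$ containing no curves, and a K\"ahler resolution $\hat S\to S$ with $b_1(\hat S)=0$.
\item A finite group $G$ acting compatibly on $T$, $T/T_0$, $V$, $S$ and $\hat S$, and faithfully on
$$M=(V\times_{T/T_0}T)\times\hat S.$$
\end{itemize}
Either of $V$ and $S$ may be a point. The action on $T$ is affine, and $G$ acts on subtori through its linear part.

Let $A\subset T$ be the largest abelian subvariety, and let $A_0$ be the identity component of $A\cap T_0$. Every curve in $T$ lies in a translate of $A$. So $M\to T/A\times S$ contracts all curves, and a class on $A$ has a well-defined degree on any curve of any modification of $M$. Put $Z=(T/A\times S)/G$.

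Let $X'$ be a normal compact K\"ahler variety bimeromorphic to $M/G$, and let $\tilde X'\to X'$ be the finite $G$-cover bimeromorphic to $M$. We use $G$-equivariant common resolutions
$$M\xleftarrow{\ q\ }W\longrightarrow\tilde X',$$
with $W$ projective over $\tilde X'$, and write $p:W\to X'$ for the induced map. The fibers of $W\to\tilde X'$ are connected and projective, so they are contracted in $T/A\times S$. Hence $X'\to Z$ is holomorphic. A prime divisor of $X'$ is \emph{vertical} if its image in $Z$ is smaller than that of $X'$.

\begin{theorem}\label{index}
Let $(X,B)$ be a $\Q$-factorial compact K\"ahler klt pair bimeromorphic to $M/G$. Suppose every branch divisor of $\tilde X\to X$ is vertical or is a component of $B$. Then there is an integer $I>0$ such that $I(K_{X'}+B')$ is Cartier for every pair $(X',B')$ occurring in any $(K_X+B)$-MMP. In particular, every such MMP terminates.
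\end{theorem}

We first fix notation for the proof. The letter $C$ denotes constants independent of $X'$ and of points of $X'$. For a divisor $E$ on $W$, put
$$a'(E)=1+\ord_E(K_W-p^*K_{X'}).$$
We define $a'(E)$ in the same way for divisors on modifications of open subsets of $W$. For an $\R$-divisor $F$, we write $F\lesssim h$ if $\ord_EF\le Ch\,a'(E)$ for all such $E$.

Log discrepancies increase along the MMP. So $a'$ is at least the log discrepancy function of the crepant pullback of $(X,B)$, which is sub-klt. On a fixed log resolution, this gives
\begin{equation}\label{basic}
1\le a(E,M)\le C\,a'(E).
\end{equation}
Consequently, an effective divisor $F$ on an open subset of $M$ with multiplicity at most $C$ at every point satisfies $F\lesssim1$.

Put $n=\dim M$, $d=\dim A_0$ and $s=\dim V$. We make the following choices once and for all.
\begin{enumerate}[label=(\alph*)]
\item A $G$-linearized ample line bundle $L_A$ on $A$, with class $\theta_0$, and invariant sections $t_0,\dots,t_d$ of $L_A|_{A_0}$ with no common zero.
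\item A $G$-linearized ample line bundle $L_V$ on $V$, invariant sections $v_0,\dots,v_s$ with no common zero, and a nonzero invariant section $\zeta$ of $mK_V-L_V$, where $|G|$ divides $m$. These exist because $K_V$ is big, after taking products of conjugates.
\item Finitely many open sets $Z_\alpha\Subset Z'_\alpha\subset Z$, with the $Z_\alpha$ covering $Z$. On each $Z'_\alpha$ we choose a tuple $u$ of $n-d-s$ holomorphic functions such that $(v,u)$ is generically a local isomorphism from the part of $M/A_0$ over $Z'_\alpha$ to $\PP^s\times\CC^{n-d-s}$. This is possible because $M/A_0\to V\times Z$ is generically finite onto its image.
\end{enumerate}

Let $D$ be the sum of the prime divisors of $X'$ that lie under $q$-exceptional divisors. They are transforms of divisors from a fixed finite set on $X$.

\begin{lemma}\label{control}
We have $p^*D\lesssim1$. Moreover, over each $Z_\alpha$ there is an effective $\Q$-divisor $F_V\lesssim1$ on $W$ such that $L_V+F_V$ has degree zero on all curves contracted by $p$.
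\end{lemma}

\begin{proof}
Let $\Delta$ be the reduced branch divisor of $\tilde X'\to X'$. We first show that $p^*\Delta\lesssim1$. Since $(X',B')$ is klt, $\ord_Ep^*B'\le a'(E)$. This handles the components of $B'$. For a vertical component $\Delta_1$, let $\mathfrak a$ be the ideal of its image in $Z$. Then $\ord_Ep^*\Delta_1\le\ord_E\mathfrak a\le Ca'(E)$ by \eqref{basic}, because only finitely many ideals $\mathfrak a$ occur.

Let $dz$ be a constant $d$-form on $T$ that is nonzero on $A_0$, and let $du$ be the wedge product of the differentials of $u$. Over $Z'_\alpha$, the $m$-canonical forms
$$\xi_j=(dz\wedge du)^{\otimes m}\,\zeta v_j\qquad(0\le j\le s)$$
on $M$ are holomorphic, generically nonzero and $G$-invariant. They descend to meromorphic forms on $X'$, whose divisors we denote by $mK_j$. For every $E$,
\begin{equation}\label{ram}
a'(E)+\ord_Ep^*K_j=a(E,M)+\tfrac1m\ord_E(\dv_M\xi_j).
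\end{equation}
By \eqref{basic}, this gives $p^*K_j\lesssim1$ over $Z_\alpha$.

Now apply \eqref{ram} to a divisor $E$ lying over a prime divisor of $X'$, so that $a'(E)$ is the ramification index. The coefficient of $K_j$ along that prime divisor is greater than $-1$. It is at least $0$ if the divisor is not in $\Delta$, and at least $1$ if it is moreover in $D$. Thus
$$K_j+\Delta\ge0\qquad\text{and}\qquad K_j+2\Delta\ge D.$$
The second inequality gives $p^*D\lesssim1$.

Finally, $F_V=m\,p^*(K_j+\Delta)-\dv_W(v_j)$ is independent of $j$. It is effective because the $v_j$ have no common zero, and it has the required properties.
\end{proof}

Fix a $G$-invariant polarization of $T/T_0$, and let $\theta_1$ be its pullback to $T$. The numbers $N_{\theta_1}(g)$ for $g\in R$ are rational with bounded denominators. After scaling, we may therefore assume that $N_{\theta_1}(g)\ge1$ whenever $g(A)\not\subset A_0$. The next proposition is the main step.

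\begin{proposition}\label{key}
For each $X'$ there are an element $f\in R$ with $f(A)=f(A_0)=A_0$, a resolution $W$, and an effective $\R$-divisor $F\lesssim1$ on $W$, such that
$$f^*\theta_0\cdot\Gamma+F\cdot\Gamma\le C\,L_V\cdot\Gamma$$
for every curve $\Gamma$ contracted by $p$.
\end{proposition}

\begin{proof}
We may assume $A_0\ne0$. Let $\omega$ be a K\"ahler form on $X'$.

Topologically, $M$ is $V\times T_0\times\hat S$. So $H^2(M)$ is spanned by the pullbacks of $H^2(T)$ and $H^2(V\times\hat S)$, and we can write
$$q_*p^*\omega=\theta+\sigma+dd^c\varphi,$$
with $\theta$ constant on $T$ and $\sigma$ pulled back from $M/T_0=V\times\hat S$. By averaging, we may take $\theta$ to be $G$-invariant. Restriction to a general $T_0$-orbit shows that $\theta|_{T_0}>0$. The divisor $\mathfrak b=\sum_{E\subset W}\nu_E(\varphi)E$ is $q$-exceptional, and
\begin{equation}\label{omega}
q^*(\theta+\sigma)-\mathfrak b\equiv p^*\omega .
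\end{equation}

\emph{Step 1: a flag of abelian subvarieties.}
For $h>0$, let $K(h)\subset A_0$ be the sum of the images of all $g\in R$ with $g(A)\subset A_0$ and $N_\theta(g)\le h$. It is $G$-invariant and increases from $0$ to $A_0$. Let $h_1<\dots<h_k$ be the values where it jumps; then $k\le d$.

The group $K(h_i)$ is the sum of the images of at most $d$ such $g$. So it is the image of a homomorphism $A^d\to A_0$ under which $\theta$ pulls back to at most $dh_i\,\theta_0^{\oplus d}$. Lemma~\ref{envelope} gives a $G$-invariant form $\eta_i\ge0$ that equals $\theta$ on $K(h_i)$, and a $(\theta-\eta_i+\sigma)$-psh function $\psi_i$ with
\begin{equation}\label{harnack}
0\le\nu_E(\varphi)-\nu_E(\psi_i)\le Ch_i\,a(E,M).
\end{equation}

\emph{Step 2: on some $W$ there is an effective divisor $F_i\lesssim h_i$ such that $-q^*\eta_i-F_i$ is $p$-nef.}
Here $p$-nef means nonnegative on the curves contracted by $p$. Fix a K\"ahler form $\omega_M$ on $M$. The class $rp^*\omega-q^*\omega_M$ is big for $r\gg0$, so on a higher $W$ it is the sum of a nef class and an effective divisor $\Xi$. Then $-q^*\omega_M-\Xi$ is $p$-nef. Choose $0<\epsilon\le h_i$ so small that $\epsilon\ord_E\Xi\le h_ia'(E)$ for all $E$.

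Demailly's regularization \cite{Dem} (see also \cite{BFJ}) gives a $(\theta-\eta_i+\sigma+\epsilon\omega_M)$-psh function $\psi$ with analytic singularities such that
$$0\le\nu_E(\psi_i)-\nu_E(\psi)\le\epsilon\,a(E,M).$$
Take $W$ high enough to resolve its singularities, and put $\mathfrak c=\sum_{E\subset W}\nu_E(\psi)E$. Then $q^*(\theta-\eta_i+\sigma+\epsilon\omega_M)-\mathfrak c$ is nef and $0\le\mathfrak c\le\mathfrak b$.

The components of $\mathfrak b-\mathfrak c$ that are not $p$-exceptional lie over $D$. They belong to a fixed finite set of divisors over $M$, so by \eqref{harnack} their coefficients are at most $C_2h_i$, for a constant $C_2$. Put
$$F_i=C_2h_i\,p^*D-(\mathfrak b-\mathfrak c)+\epsilon\Xi .$$
By Lemma~\ref{control}, $F_i\lesssim h_i$. By \eqref{omega}, on curves contracted by $p$ we have
$$-q^*\eta_i-F_i\equiv\bigl(q^*(\theta-\eta_i+\sigma+\epsilon\omega_M)-\mathfrak c\bigr)+\epsilon\,(-q^*\omega_M-\Xi),$$
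which is $p$-nef. Since $\eta_i\ge0$, the divisor $-F_i$ is $p$-nef as well. The pushforward of $F_i$ to $\tilde X'$ is effective by the choice of $C_2$. So $F_i\ge0$ by the negativity lemma.

\emph{Step 3: the endomorphism.}
Take one $W$ for all $i$, and put
$$\Theta=\theta_1+\sum_ih_i^{-1}\eta_i .$$
This form is positive on $A$, since $\theta_1|_A$ has kernel $\operatorname{Lie}A_0$ and $\eta_k$ is positive on $A_0$.

Let $g\in R$ be nonzero. If $g(A)\not\subset A_0$, then $N_\Theta(g)\ge N_{\theta_1}(g)\ge1$. Otherwise, let $i$ be the largest index with $h_i\le N_\theta(g)$. Then $g(A)\subset K(N_\theta(g))=K(h_i)$, so
$$N_\Theta(g)\ge N_{\eta_i}(g)/h_i=N_\theta(g)/h_i\ge1.$$
Lemma~\ref{lattice} therefore gives $f$ with $f^*\theta_0\cdot\Gamma\le C_3\Theta\cdot\Gamma$ for all curves $\Gamma$. Since $L_V$ is ample, $\theta_1\cdot\Gamma\le CL_V\cdot\Gamma$. By Step 2, we may take $F=C_3\sum_ih_i^{-1}F_i$.
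\end{proof}

\begin{proof}[Proof of Theorem~\ref{index}]
Fix $x\in X'$ and a point $\tilde x\in\tilde X'$ over it. Let $H\subset G$ be the stabilizer of $\tilde x$, and let $W_{\tilde x}$ be the fiber of $W$ over $\tilde x$. Germs of holomorphic functions at $x$ are the same as $H$-invariant holomorphic functions near $W_{\tilde x}$. Choose $\alpha$ such that $x$ lies over $Z_\alpha$. We will construct the spaces $P_l$ of Lemma~\ref{local}.

\emph{Step 1: an equivariant projection.}
Let $U\subset T/A$ be a small $H$-invariant ball around the image of $\tilde x$, and let $T_U\subset T$ be its preimage. Choose a holomorphic map $r:T_U\to A$ with $r(y+a)=r(y)+a$ for $a\in A$, and put
$$\rho(y)=\sum_{\gamma\in H}\gamma^{-1}r(\gamma y).$$
Then $\rho$ is $H$-equivariant and $\rho(y+a)=\rho(y)+|H|a$. Take $f$ and $F$ from Proposition~\ref{key}. Since $f|_{A_0}$ is an isogeny, the map
$$\Phi=(f\rho,\operatorname{pr}):M|_U\longrightarrow A_0\times M/A_0$$
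is a local isomorphism. Consider the $H$-linearized line bundle $L=(f\rho)^*L_A\otimes L_V$ near $W_{\tilde x}$.

\emph{Step 2: for some $k>0$ there is an invariant section $\tau$ of $L^{-k}$ near $W_{\tilde x}$ with $\dv\tau\lesssim k$.}
For a curve $\Gamma\subset W_{\tilde x}$, Proposition~\ref{key} and Lemma~\ref{control} give
$$L\cdot\Gamma=|H|^2f^*\theta_0\cdot\Gamma+L_V\cdot\Gamma\le-\bigl(|H|^2F+CF_V\bigr)\cdot\Gamma .$$
The morphism $W\to\tilde X'$ is projective and bimeromorphic, so near $W_{\tilde x}$ there is an effective relatively anti-ample divisor. Add a small multiple of it to $|H|^2F+CF_V$ and perturb the coefficients. We obtain an effective $\Q$-divisor $F'\lesssim1$ such that $-L-F'$ is ample on $W_{\tilde x}$.

For sufficiently divisible $k$, the bundle $-k(L+F')$ is generated by sections near $W_{\tilde x}$. By Bertini's theorem, a general member $F''$ satisfies $\ord_EF''\le a'(E)$. This gives a section of $L^{-k}$ with divisor $kF'+F''\lesssim k$. Since $a'$ is $G$-invariant, the product of its $H$-conjugates is the required $\tau$, with $k$ replaced by $k|H|$.

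\emph{Step 3: local functions.}
Consider the $H$-invariant map
$$\Psi=(t,v,u)\circ\Phi$$
to $\PP^d\times\PP^s\times\CC^{n-d-s}$. The map $(t,v,u)$ is one of finitely many fixed maps, and $\Phi$ is a local isomorphism. So over $Z_\alpha$, the ramification divisor $R_\Psi\subset M|_U$ has multiplicity at most $C$ at every point, whatever $f$ is.

Let $l\in k\mathbb N$. Let $Q\ne0$ be a polynomial that is homogeneous of degree $l$ in $t$, homogeneous of degree $l$ in $v$, and of degree at most $l$ in $u$. Its divisor has multiplicity at most $3l$ everywhere, hence log canonical threshold at least $1/(3l)$. Crepant pullback by $\Psi$ preserves the sub-lc property, so
$$\ord_E\Psi^*Q\le3l\bigl(a(E,M)+\ord_ER_\Psi\bigr)\le Cl\,a'(E).$$
Now $\Psi^*Q$ is an invariant section of $L^l$. So $\tau^{l/k}\Psi^*Q$ is a nonzero germ in $\OO_{X',x}$, and its divisor on $W$ is $\lesssim l$. Orders of vanishing and log discrepancies are multiplied by the same ramification index under a finite cover. Hence this germ satisfies Lemma~\ref{local}(2) on $X'$.

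Let $P_l$ be the space of these germs, together with $0$. Then $P_lP_{l'}\subset P_{l+l'}$ and
$$\dim P_l\ge\frac{l^n}{d!\,s!\,(n-d-s)!}\ge\frac{l^n}{n!}.$$
By Lemma~\ref{local}, the Cartier index of $K_{X'}+B'$ at $x$ is bounded independently of $x$ and $X'$. Termination follows from Proposition~\ref{term}.
\end{proof}

It remains to put the varieties of Theorems~\ref{thmA} and~\ref{thmB} into this setting. The first reduction follows Kawamata's structure theorem \cite{Kaw}.

\begin{proof}[Proof of Theorem~\ref{thmA}]
A subvariety through a very general point of a variety of general type is of general type. So the hypothesis on the Albanese fiber passes to finite covers. Taking the Galois closure adds no branch divisors, so we may assume $\tilde X\to X$ is Galois with group $G$. Let $M_0$ be an equivariant resolution of $\tilde X$, and let $T$ be its Albanese torus.

We have $\kappa(M_0)\ge0$ by \cite[Theorem 3.1]{Hua}, whose proof applies to the Stein factorization of the Albanese map. Let $F$ be a smooth model of a very general Iitaka fiber. Since $\kappa(F)=0$, its Albanese map is surjective with connected fibers \cite{Kaw}. A general fiber $F'$ of this map is contracted in $T$, so it is of general type. Subadditivity over tori \cite[Theorem A]{Wan} gives $0\ge\kappa(F')=\dim F'$. Thus $F$ is bimeromorphic to a torus. Its fibers over $T$ are of general type too, so this torus is an \'etale cover of a translate of a subtorus $T_0\subset T$.

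The image of $H_1(F,\mathbb Z)$ in $H_1(T,\mathbb Z)$ is independent of $F$ and contains $kH_1(T_0,\mathbb Z)$ for some $k>0$. Replace $M_0$ by its pullback under multiplication by $k$ on $T$, and replace $G$, $T$ and $T_0$ accordingly. The new cover is Galois, since affine automorphisms of $T$ lift, and it has the same branch divisors. Now $F$ maps bimeromorphically onto a translate of $T_0$.

Let $V$ be a smooth projective $G$-model of the base of the Iitaka fibration. Its Albanese variety is $T/T_0$, and $M_0$ is equivariantly bimeromorphic to $M=V\times_{T/T_0}T$. Since $K_M$ is the pullback of $K_V$, we have $\kappa(V)=\kappa(M)=\dim V$. So Theorem~\ref{index} applies with $S$ a point.
\end{proof}

For the second theorem we use the following results. Let $Y$ be a compact K\"ahler variety with canonical singularities and $K_Y\sim_\Q0$.
\begin{enumerate}[label=(\roman*)]
\item The Albanese map of $Y$ is surjective and becomes a product after a finite \'etale base change \cite[Section 4]{CGGN}.
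\item A quasi-\'etale cover of $Y$ is a product of a torus, projective Calabi--Yau varieties and irreducible symplectic varieties \cite[Theorem A]{BGL}.
\item A nef and big class on $Y$ is the pullback of a K\"ahler class by a bimeromorphic morphism onto a normal variety \cite[Theorem 1.4]{HX}. In particular, it is K\"ahler if it is positive on all curves.
\item If $Y$ is irreducible symplectic of dimension $2k$, then $H^2(Y,\Q)$ carries a nondegenerate quadratic form $q_Y$ compatible with the Hodge structure. It has exactly one positive direction on $H^{1,1}_\R$, and $\alpha^{2k}=c\,q_Y(\alpha)^k$ with $c>0$. If $q_Y(\ell)>0$ for a rational $(1,1)$-class $\ell$, then $Y$ is projective \cite{BL}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By \cite{Ou}, a resolution of $X$ has pseudo-effective canonical class. Let $X_{\min}$ be its good minimal model (Theorem~\ref{gmm}). The hypothesis forces $K_{X_{\min}}\sim_\Q0$. It also implies:
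\begin{center}
$(*)$\quad no finite cover of $X_{\min}$ has a nef line bundle with $c_1\ne0$ in real cohomology.
\end{center}
Indeed, on a Galois closure, a power of the product of the conjugates of such a bundle would descend to $X_{\min}$.

\emph{Step 1: a product cover.}
Take a Galois quasi-\'etale cover of $X_{\min}$ of maximal irregularity. Pull it back by multiplication by a sufficiently divisible integer on its Albanese torus. By (i), we get a Galois cover $T\times S_0\to X_{\min}$; let $G$ be its group. By (ii), maximality and $(*)$, a quasi-\'etale cover of $S_0$ is a product $\prod Y_j$ of irreducible symplectic varieties. In particular, $S_0$ has no $1$-forms and no vector fields. So the projection to $T$ is the Albanese map and $\operatorname{Aut}(S_0)$ is discrete. Hence $G$ acts diagonally.

\emph{Step 2: contracting all curves of $S_0$.}
Let $Y=Y_j$. Suppose a class $\alpha$ in the closure of the positive cone has degree zero on all curves. We claim that $\alpha$ is nef. For a K\"ahler class $\omega$ and $0\le t<1$, the class $(1-t)\omega+t\alpha$ has positive top power and is positive on all curves. If it is nef, then it is big by \cite{DP}, hence K\"ahler by (iii). So the set of $t\in[0,1)$ for which it is K\"ahler is open and closed. This proves the claim.

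Under $q_Y$, curve classes correspond to rational $(1,1)$-classes. By (iv) and $(*)$, the form $q_Y$ is negative semidefinite on the rational $(1,1)$-classes. A nonzero class in the kernel of this restriction would have degree zero on all curves. Up to sign it would be nef, contradicting $(*)$. So the restriction is negative definite. Its orthogonal complement therefore contains a class $\alpha_j$ of the positive cone. This class is nef and big, and has degree zero on all curves.

Pull $\sum\alpha_j$ back to a Galois closure $S_1$ of $\prod Y_j\to S_0$, and apply (iii). We obtain a bimeromorphic morphism $S_1\to\bar S_1$ contracting all curves. Every curve in $\bar S_1$ would be the image of a curve in $S_1$, by Hironaka's Chow lemma. So $\bar S_1$ has no curves. For the same reason, a meromorphic map from a normal compact variety to a variety without curves is holomorphic. Hence the Galois group acts on $\bar S_1$. The quotient $S$ is bimeromorphic to $S_0$ and has no curves, so $G$ acts on it. We are now in the setting of Theorem~\ref{index}, with $V$ a point, $T_0=T$, and $\hat S$ an equivariant resolution of $S_0$.

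\emph{Step 3: all branch divisors are vertical.}
Suppose a branch divisor of $\tilde X\to X$ dominates $Z$, and let $\gamma\ne1$ lie in its inertia group. The fixed locus of $\gamma$ in $T\times S$ then dominates $T/A\times S$. So $\gamma$ acts trivially on $T/A\times S$ and has a fixed point on $T$. Its linear part is therefore nontrivial, and $\gamma-1$ is a nonzero homomorphism $T\to A$. Pulling back an ample line bundle from $A$ contradicts $(*)$. Theorem~\ref{index} now applies for any boundary $B$.
\end{proof}

\begin{remark}
If $K_X+B\sim_\Q N\ge0$, then $B$ and $B+\epsilon N$ define the same MMPs. So the cover in Theorem~\ref{thmA} may also be branched along $N$. For instance, every MMP terminates for every $\Q$-factorial K\"ahler klt pair bimeromorphic to a terminal quasi-\'etale quotient of a torus. Similarly, cyclic covers branched along general ample divisors show that Theorem~\ref{thmA} contains the case where $B$ or $K_X+B$ is big.
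\end{remark}

\begin{remark}
Numerical algebraic dimension zero implies algebraic dimension zero. If one assumes only the latter, the proof of Theorem~\ref{thmB} goes through unless some $Y_j$ has a nef line bundle with nonzero isotropic class but no nonconstant meromorphic function. The SYZ conjecture for singular symplectic varieties would exclude this. We have not used that conjecture.
\end{remark}

\end{document}
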